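\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\CC}{\mathbb C}
\newcommand{\FF}{\mathbb F}
\newcommand{\HH}{\mathbb H}
\newcommand{\KK}{\mathbb K}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\aA}{\mathcal A}
\newcommand{\gG}{\mathcal G}
\newcommand{\mm}{\mathfrak m}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\Ham}{Ham}
\DeclareMathOperator{\Symp}{Symp}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\Coker}{Coker}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\U}{U}
\DeclareMathOperator{\PU}{PU}

\title[Finite groups of Hamiltonian diffeomorphisms]
{A uniform fixed point theorem for finite groups of Hamiltonian
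diffeomorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For every $n$ we find a constant $C(n)$ such that any finite group of
Hamiltonian diffeomorphisms of any closed connected symplectic manifold of
dimension $2n$ has a normal abelian subgroup of index at most $C(n)$ with a
fixed point. In particular, Hamiltonian diffeomorphism groups satisfy
Jordan's theorem with a constant that depends only on the dimension.

For $p$-groups we obtain a sharp result. If $p>n+1$, then every finite
$p$-group of Hamiltonian diffeomorphisms is abelian, and its fixed point set
has the same total mod $p$ Betti number as the manifold. Both conclusions can
fail for every prime $p\leq n+1$. The classification of finite simple groups
is not needed.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{}
The subject of this paper is the finite subgroups of the group
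$\Ham(X,\omega)$ of Hamiltonian diffeomorphisms of a closed connected
symplectic manifold $(X,\omega)$ of dimension $2n$.

The familiar examples come from effective Hamiltonian actions of compact
connected Lie groups. The moment map shows that a maximal torus of such a
group has a fixed point, so its dimension is at most $n$. Every finite
subgroup meets some maximal torus in a subgroup whose index is bounded in
terms of $n$. Thus the dimension of $X$ alone controls these finite groups,
however complicated the topology of $X$ may be.

An arbitrary finite subgroup of $\Ham(X,\omega)$ comes with no connected
group and no moment map. Each element is Hamiltonian isotopic to the identity,
but the isotopies are unrelated to one another. Is such a group still
controlled by the dimension? We will show that it is.

\subsection{Jordan groups and fixed points}
A group is called Jordan if all its finite subgroups have abelian subgroups of
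uniformly bounded index. Jordan proved this for $\GL(n,\CC)$. Csik\'os, Pyber
and Szab\'o showed that $\Diff(T^2\times S^2)$ is not Jordan \cite{CPS1}, and
that the property holds for all compact manifolds if ``abelian'' is weakened
to ``nilpotent'' \cite{CPS2}.

The symplectic side of the question was opened by Mundet i Riera \cite{M1}. He
proved that $\Symp(T^2\times S^2,\omega)$ is Jordan for each $\omega$, and that
no constant works for all $\omega$. The first statement was extended to all
closed symplectic $4$-manifolds in \cite{MSC}. The work closest to ours is
\cite{M2}, where Mundet i Riera proved, using the classification of finite
simple groups, that $\Ham(X,\omega)$ is Jordan. He also proved that finite
$p$-subgroups of $\Ham(X,\omega)$ have subgroups of bounded index with a fixed
point. The constants in \cite{M2} depend on the cohomology ring of $X$, so
they do not exclude any particular finite group from acting in dimension $2n$.
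Our main result is the following.

\begin{theorem}\label{thm:main}
For every $n$ there is a constant $C(n)$ with the following property. Let
$(X,\omega)$ be a closed connected symplectic manifold of dimension $2n$ and
let $G\subset\Ham(X,\omega)$ be a finite subgroup. Then $G$ has a normal
abelian subgroup $A$, which can be generated by $n$ elements, such that
$$[G:A]\leq C(n)\qquad\text{and}\qquad X^A\neq\emptyset.$$
\end{theorem}

For a prime $p$, write $b_p(Y)=\sum_i\dim H^i(Y;\FF_p)$. The next theorem
determines the primes for which a $p$-group need not be replaced by a
subgroup.

\begin{theorem}\label{thm:p}
Let $p$ be a prime and let $n\geq 1$.
\begin{enumerate}
\item If $p>n+1$, then for every closed connected symplectic $2n$-manifold
$(X,\omega)$, every finite $p$-subgroup $P\subset\Ham(X,\omega)$ is abelian,
can be generated by $n$ elements, and satisfies
$$b_p(X^P)=b_p(X).$$
\item If $p\leq n+1$, then for some such manifold $\Ham(X,\omega)$ contains a
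nonabelian finite $p$-group without fixed points.
\end{enumerate}
\end{theorem}

These are symplectic counterparts of two theorems on rationally connected
varieties of complex dimension $n$. Theorem \ref{thm:main} corresponds to the
uniform fixed point and Jordan theorems of Prokhorov and Shramov \cite{PS},
which rest on Birkar's boundedness of Fano varieties \cite{Bi}. Theorem
\ref{thm:p} corresponds to a theorem of J.~Xu \cite{Xu}, in which the same
threshold $p>n+1$ appears. Our theorems require no positivity assumption on
$X$.

\begin{corollary}\label{cor:linear}
Every locally finite subgroup of $\Ham(X,\omega)$ has an orbit with at most
$C(n)$ points and embeds in $\GL(2nC(n),\RR)$. Only finitely many nonabelian
finite simple groups act effectively by Hamiltonian diffeomorphisms on closed
connected symplectic manifolds of a given dimension.
\end{corollary}

There is also a consequence for the identity component $\Symp_0(X,\omega)$ of
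the symplectomorphism group.

\begin{corollary}\label{cor:symp}
Every finite subgroup of $\Symp_0(X,\omega)$ has a nilpotent subgroup of class
at most $2$ whose index is bounded in terms of $n$.
\end{corollary}

The Heisenberg groups acting on $T^2\times S^2$ show that one cannot ask for an
abelian subgroup here; see \cite{M1} and \cite[\S1]{M2}.

The input from Floer theory concerns one element at a time: if
$g\in\Ham(X,\omega)$ has finite order, then $b_p(X^g)=b_p(X)$. This goes back
to Atallah and Shelukhin \cite{AS} in the monotone case, and it holds in
general by the foundational work in \cite{BX,BSWX}. Our contribution is to
pass from cyclic groups to arbitrary finite groups without any bound on the
Betti numbers. The central step is a topological result on actions of
$(\ZZ/p)^2$ in dimensions below $2p-2$ (Proposition \ref{prop:rank2}). It is
proved by filtering group cochains by polynomial degree.

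Section \ref{s:main} contains the proof of Theorem \ref{thm:main}, assuming
Proposition \ref{prop:rank2}. That proposition and Theorem \ref{thm:p} are
proved in Section \ref{s:p}, and the corollaries in Section \ref{s:cor}. We use
a group theoretic theorem of Mundet i Riera and Turull, whose original proof
relies on the classification of finite simple groups. The Appendix proves the
case we need without the classification.

\subsection{Notation and conventions}
Manifolds and actions are smooth. The components of a closed manifold may have
different dimensions. The pair $(X,\omega)$ is always closed, connected and of
dimension $2n\geq2$. Outside the Appendix, \emph{bounded} means bounded above
by a function of $n$ alone. A \emph{bounded power} of $h$ is an element $h^k$
with $k\geq1$ bounded. We denote by $G^{[k]}$ the subgroup generated by the
$k$-th powers of the elements of a group $G$. A \emph{section} of $G$ is a
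quotient of a subgroup.

Given a finite group $G$ of symplectomorphisms, we fix a $G$-invariant
compatible almost complex structure. Fixed point sets are then closed almost
complex submanifolds, and each stabilizer $G_x$ embeds in
$\U(T_xX)\simeq\U(n)$. An abelian subgroup of $G_x$ acts on $T_xX$ through $n$
characters, its \emph{weights} at $x$. In particular it can be generated by
$n$ elements.

\section{Proof of Theorem \ref{thm:main}}\label{s:main}

\subsection{}\label{ss:main}
We first deduce the theorem from three propositions, which are established in
the subsections that follow.

\begin{prop}\label{prop:abelian}
There is an integer $e=e(n)\geq1$ such that $A^{[e]}$ has a fixed point for
every finite abelian subgroup $A\subset\Ham(X,\omega)$.
\end{prop}

\begin{prop}\label{prop:rank}
Let $G\subset\Symp_0(X,\omega)$ be finite. Every subgroup of $G$ of prime power
order can be generated by a bounded number of elements. A section of $G$ of
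exponent $k$ has order bounded in terms of $n$ and $k$.
\end{prop}

\begin{prop}\label{prop:normalizer}
There is an integer $f=f(n)\geq1$ with the following property. If
$G\subset\Symp_0(X,\omega)$ is finite and $h\in G$ normalizes an abelian
subgroup $A\subseteq G\cap\Ham(X,\omega)$, then $h^f$ centralizes $A$.
\end{prop}

Let $G\subset\Ham(X,\omega)$ be finite, and assume first that $G$ is soluble.
Let $F$ be its Fitting subgroup, so that $C_G(F)\subseteq F$. A maximal abelian
normal subgroup of the nilpotent group $F$ is its own centralizer in $F$. By
Proposition \ref{prop:normalizer} it contains $B=F^{[f]}$. Thus $B$ is an
abelian normal subgroup of $G$. By Proposition \ref{prop:rank}, $F/B$ has
bounded order and $B$ has a bounded number of generators.

Let $h\in G$. By Proposition \ref{prop:normalizer}, a bounded power of $h$ acts
trivially on both $B$ and $F/B$. The automorphisms of $F$ with this property
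form the group of cocycles $Z^1(F/B;B)$, and the coboundaries are the
conjugations by elements of $B$. Since $|F/B|$ annihilates $H^1(F/B;B)$, a
bounded power of $h$ lies in $B\,C_G(F)\subseteq F$. Hence $G/B$ has bounded
exponent, and therefore bounded order.

To treat an arbitrary $G$ we use the following case of the main theorem of
\cite{MT}.

\begin{theorem}[Mundet i Riera, Turull]\label{thm:MT}
Suppose that every soluble subgroup of a finite group $G$ has an abelian
subgroup of index at most $J$ which can be generated by $r$ elements. Then $G$
has an abelian subgroup whose index is bounded in terms of $J$ and $r$.
\end{theorem}

It follows that any finite $G\subset\Ham(X,\omega)$ has an abelian subgroup of
bounded index. The intersection $A_0$ of its conjugates also has bounded index.
Put $A=A_0^{[e]}$. This subgroup is normal in $G$, it has bounded index by
Proposition \ref{prop:rank}, and it has a fixed point by Proposition
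\ref{prop:abelian}. Consequently it can be generated by $n$ elements. This
proves Theorem \ref{thm:main}.

\subsection{Hamiltonian diffeomorphisms of finite order}\label{ss:floer}
If a finite $p$-group $P$ acts on a closed manifold $Y$, then Smith's
inequality says that $b_p(Y^P)\leq b_p(Y)$. We call the action \emph{maximal}
if equality holds. An element acts maximally if the group it generates does.
We will use two standard facts.
\begin{enumerate}
\item[(S1)] If the action is maximal, then $P$ preserves every component of
$Y$ and acts maximally on it. In particular every component contains a fixed
point.
\item[(S2)] If $|P|=p$ and the action is maximal, then $P$ acts trivially on
$H^*(Y;\FF_p)$, and the mod $p$ spectral sequence of the Borel fibration
degenerates at $E_2$.
\end{enumerate}
For (S1), apply Smith's inequality to each orbit of components. For (S2), see
\cite[Chap.~VII, \S1]{Bre}.

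We also quote three facts from filtered Floer theory with coefficients in
$\FF_p$. Bai and Xu \cite{BX} construct this theory on all closed symplectic
manifolds.
\begin{enumerate}
\item[(F1)] A nondegenerate $\phi\in\Ham(X,\omega)$ has a barcode. The number
of its finite bars is at most the number of fixed points of $\phi$, and their
lengths are at most the Hofer norm of $\phi$ \cite{UZ,BX}. We write
$\beta(\phi)$ for the sum of these lengths.
\item[(F2)] If $g\in\Ham(X,\omega)$ has finite order, there is $\epsilon>0$
such that every sufficiently small nondegenerate Hamiltonian perturbation of
$g$ has exactly $\frac12(b_p(X^g)-b_p(X))$ finite bars longer than $\epsilon$.
\item[(F3)] If $\phi^p$ is nondegenerate, then
$\beta(\phi^p)\geq p\,\beta(\phi)$.
\end{enumerate}
Statement (F2) is the Morse--Bott form of the Arnold inequality. The short bars
account for the differentials of the local Floer complexes at the components
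of $X^g$ \cite[\S3 and Appendix~C]{BSWX}. All these components consist of
contractible orbits \cite[Theorem~1.5]{BSWX}, their local Floer homology is
their singular homology \cite[\S1.2]{AS}, and the total Floer homology has
dimension $b_p(X)$. Statement (F3) is Shelukhin's inequality \cite{She}. The
filtered equivariant pair of pants equivalence on which it rests is established
for all closed symplectic manifolds in \cite{BX}; see also
\cite[Remark~1.10]{BSWX} for $p=2$.

\begin{theorem}\label{thm:floer}
If $g\in\Ham(X,\omega)$ has finite order, then $b_p(X^g)=b_p(X)$ for every
prime $p$.
\end{theorem}

\begin{proof}
We follow the argument of \cite{AS}. Let $m$ be the order of $g$, and let
$\psi_s$ be the Hamiltonian flow of a $g$-invariant Morse function. For every
$j$ we have $(g^j\psi_s)^m=\psi_{ms}$. So there is $s_0>0$ such that, for
$0<s<s_0$, all the maps $g^j\psi_s$ are nondegenerate and fix only critical
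points of the function. By (F1) there is a constant $c$ with
$\beta(g^j\psi_s)\leq c$ for all such $j$ and $s$. By (F3),
$\beta(g\psi_s)\leq cp^{-k}$ whenever $0<s<s_0p^{-k}$. Hence
$\beta(g\psi_s)\to0$ as $s\to0$, and (F2) gives the result.
\end{proof}

If the order of $g$ is a power of $p$, the theorem follows already from Smith's
inequality and the inequality $b_p(X^g)\geq b_p(X)$ contained in (F2). This
case suffices for Theorem \ref{thm:p}, for Corollary \ref{cor:symp}, and for
all of Theorem \ref{thm:main} except the assertion that the different Sylow
subgroups of $A$ have a \emph{common} fixed point.

\begin{lemma}\label{lemma:roots}
Let $g\in\Ham(X,\omega)$ have finite order and let $q$ be a power of a prime
$p$. Then the $p$-group $\la g\ra/\la g^q\ra$ preserves each component of
$X^{g^q}$ and acts maximally on it. In particular, $g$ has a fixed point in
each component.
\end{lemma}

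\begin{proof}
By Theorem \ref{thm:floer} we have $b_p(X^g)=b_p(X^{g^q})$. Apply (S1).
\end{proof}

\subsection{Fixed points of abelian groups}

\begin{lemma}\label{lemma:elementary}
Let $p>2n$, and let an elementary abelian $p$-group $E$ act on a closed
manifold $Y$ of dimension at most $2n$. Suppose that every element outside the
union of at most $n$ proper subgroups of $E$ acts maximally. Then $E$ acts
maximally.
\end{lemma}

\begin{proof}
Call the given proper subgroups exceptional, and call a subgroup $H$ good if it
lies in none of them. Since $p>n$, a good subgroup contains an element outside
their union. We prove by induction on the rank that good subgroups act
maximally. This is clear in rank at most $1$. If $H$ has rank $2$, at least
$p+1-n\geq n+1$ of its subgroups of order $p$ are good, and Proposition
\ref{prop:rank2} applies. If $H$ has larger rank, choose a good subgroup $K$ of
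index $p^2$. Then $K$ and the $p+1$ subgroups strictly between $K$ and $H$ act
maximally, and Proposition \ref{prop:rank2} applies to the action of $H/K$ on
$Y^K$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:abelian}]
Choose $x\in X$ whose stabilizer $S=A_x$ has the largest possible order. It
suffices to bound the exponent of $A/S$.

Let $\chi_1,\dots,\chi_n$ be the weights of $S$ at $x$. Given a subgroup
$K\subseteq S$, call $y\in K$ \emph{generic in $K$} if $\chi_i(y)\neq1$ for
each $\chi_i$ that is nontrivial on $K$. In that case $X^y$ and $X^K$ have the
same tangent space at $x$, hence the same component through $x$. To find
generic elements we will use that a finite group cannot be covered by $n$
cosets of subgroups of index greater than $n$.

\smallskip
\emph{Step 1. No prime $p>\max\{2n,n^n\}$ divides $|A/S|$.}
Otherwise there is a subgroup $H_0\subseteq A$ containing $S$ with index $p$.
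Define characters $\psi_i$ of $H_0$ by $\psi_i(y)=\chi_i(y^p)$. Starting from
$H_0$, pass to the kernel of $\psi_i^p$ whenever this character is nontrivial
of order at most $n$ on the current subgroup. After at most $n$ steps we reach
a subgroup $H$ on which every $\psi_i^p$ is trivial or has order greater than
$n$. We have $|H|\geq p|S|/n^n>|S|$.

Let $K=H^{[p]}\subseteq S$ and $E=H/K$, and let $Y$ be the component of $X^K$
through $x$. The character $\chi_i$ is nontrivial on $K$ exactly when $\psi_i$
is nontrivial on $H$. For such an $i$ there are two possibilities. Either
$\psi_i$ is trivial on $K$, and then its kernel defines a proper subgroup of
$E$, which we call exceptional; or $\psi_i|_K$ has order greater than $n$.

It follows that each element of $E$ outside the exceptional subgroups has a
representative $y\in H$ such that $y^p$ is generic in $K$. Then $Y$ is a
component of $X^{y^p}$. By Lemma \ref{lemma:roots}, $y$ preserves $Y$ and acts
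maximally on it. These elements generate $E$, because $E$ is not a union of
$n+1<p$ proper subgroups. So $E$ acts on $Y$, and Lemma
\ref{lemma:elementary} shows that $H$ has a fixed point. This contradicts the
choice of $S$.

\smallskip
\emph{Step 2. For each prime $p$, the $p$-part of the exponent of $A/S$ is
bounded in terms of $n$ and $p$.}
Put $S_0=S$. Given $S_j$, let $q_j$ be the least power of $p$ greater than
$[S:S_j]$. If some $\chi_i$ is nontrivial of order at most $nq_j$ on $S_j$, let
$S_{j+1}$ be its kernel in $S_j$. Otherwise stop. After at most $n$ steps we
obtain a subgroup $K\subseteq S$ and a power $q>[S:K]$ of $p$, bounded in terms
of $n$ and $p$, such that each $\chi_i|_K$ is trivial or has order greater than
$nq$.

Suppose that $A/S$ has an element of order $q$. Then so does $A/K$; let
$z\in A$ represent such an element. If $\chi_i$ is nontrivial on $K$, then
$\chi_i^q$ has order greater than $n$ on $K$. So there is $s\in K$ such that
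$(zs)^q$ is generic in $K$. By Lemma \ref{lemma:roots}, $zs$ fixes a point in
the component of $X^K$ through $x$. The stabilizer of that point has at least
$q|K|>|S|$ elements, which is again a contradiction.
\end{proof}

\subsection{A bound on the rank}

\begin{proof}[Proof of Proposition \ref{prop:rank}]
Let $E\subseteq G$ be an elementary abelian $p$-group. It acts freely on the
bundle $W$ of unitary frames of $X$, which is a closed connected manifold of
dimension $d=2n+n^2$. By Browder's theorem on free actions
\cite[Theorem~1.1]{Bro},
$$|E|\quad\text{divides}\quad\prod_{i=1}^{d}\exp H^{i+1}(E;H_i(W;\ZZ)),$$
where $\exp$ denotes the exponent.

The group $E$ acts on $W$ by principal bundle automorphisms, and it acts
trivially on $H_*(X;\ZZ)$. So it acts trivially on the second page
$H_*(X;\ZZ)\otimes H_*(\U(n);\ZZ)$ of the Serre spectral sequence. Hence
$H_i(W;\ZZ)$ has a filtration with at most $2n+1$ nonzero quotients, all of
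them trivial $E$-modules. The positive degree cohomology of $E$ with trivial
coefficients is annihilated by $p$. Therefore $E$ has rank at most $(2n+1)d$.

It is classical that a bound on the ranks of the elementary abelian subgroups
of a finite $p$-group gives a bound, independent of $p$, on the number of
generators of all its subgroups; see for instance \cite[Lemma~3.1]{CPS2}. This
proves the first assertion. Now consider a section of exponent $k$. In each of
its Sylow subgroups, a maximal abelian normal subgroup is its own centralizer
and has order bounded in terms of $n$ and $k$. So the Sylow subgroups have
order bounded in terms of $n$ and $k$, and only primes dividing $k$ occur.
\end{proof}

\subsection{Normalizers of abelian groups}
As in \cite{M2,CPS2}, we let the normalizer permute the weights at a fixed
component. The number of fixed components is now unbounded, so we must first
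bound the orbit of a single component.

Let $\Gamma$ be a finite group generated by $n+1$ elements. Define the
\emph{width} of a finite dimensional $\FF_p\Gamma$-module to be the largest
dimension of a submodule generated by one vector. Passing to a submodule or to
a quotient does not increase the width.

\begin{lemma}\label{lemma:width}
Let $V'$ and $V''$ have width at most $\lambda$. The following modules have
width bounded in terms of $n$ and $\lambda$:
\begin{enumerate}
\item any extension $V$ of $V''$ by $V'$;
\item $H^i(E;V')$, where $i\leq2n$ and $E$ is a normal elementary abelian
$p$-subgroup of $\Gamma$ of rank at most $n$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $v\in V\setminus V'$. Choose a subspace $V_0\ni v$ mapping
isomorphically onto the submodule of $V''$ generated by the image of $v$.
Applying the $n+1$ generators of $\Gamma$ to a basis of $V_0$ gives at most
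$(n+1)\lambda$ vectors of $V_0\oplus V'$. Their components in $V'$ generate a
submodule $V_1$ of dimension at most $(n+1)\lambda^2$, and $V_0\oplus V_1$ is a
submodule containing $v$.

(2) The $i$-th term of the minimal free resolution of $\FF_p$ over $\FF_pE$ has
bounded rank. So every class in $H^i(E;V')$ comes from $H^i(E;V_1)$ for some
$\Gamma$-submodule $V_1\subseteq V'$ whose dimension is bounded in terms of $n$
and $\lambda$. The dimension of the $\Gamma$-module $H^i(E;V_1)$ is then
bounded in the same way.
\end{proof}

\begin{lemma}\label{lemma:components}
Let $\Gamma=\la A,h\ra$ be a finite group, where $A$ is a normal abelian
$p$-subgroup generated by $n$ elements. Let $\Gamma$ act on a closed connected
manifold $Y$ of dimension at most $2n$, preserving an almost complex structure.
Suppose that $A$ fixes $x\in Y$ and that $H^*(Y;\FF_p)$ has width at most
$\lambda$. Then $h^k$ preserves the component of $Y^A$ through $x$ for some
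$k\geq1$ bounded in terms of $n$ and $\lambda$.
\end{lemma}

\begin{proof}
We use induction on $\dim Y$, and we take cohomology with coefficients in
$\FF_p$. We may assume that $\Gamma$ acts effectively and that $A\neq1$. Let
$E=\{a\in A\mid a^p=1\}$, which is normal in $\Gamma$. Consider the composition
$$H^*(Y^E)\longrightarrow H^*(BE)\otimes H^*(Y^E)=H^*_E(Y^E)
\longrightarrow H^*_E(Y),$$
where the second arrow is the equivariant Gysin map. The composition is
$\Gamma$-equivariant and its image lies in degrees at most $2n$.

It is also injective. Indeed, the Gysin map followed by restriction to $Y^E$ is
multiplication by the equivariant Euler class of the normal bundle. On each
component this class is the product of the first Chern classes of some
nontrivial characters of $E$, plus a nilpotent element. So it is not a zero
divisor.

By the Borel spectral sequence, $H_E^{\leq2n}(Y)$ has a $\Gamma$-invariant
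filtration of bounded length whose quotients are subquotients of the modules
$H^i(E;H^j(Y))$ with $i+j\leq2n$. By Lemma \ref{lemma:width}, the width
$\lambda'$ of $H^*(Y^E)$ is bounded in terms of $n$ and $\lambda$.

Let $Y'$ be the component of $Y^E$ through $x$. Applying the last bound to its
characteristic function, we see that the $\Gamma$-orbit of $Y'$ consists of at
most $\lambda'$ components. So $\la A,h^k\ra$ preserves $Y'$ for some
$1\leq k\leq\lambda'$, and $H^*(Y')$ has width at most $\lambda'$ for this
group. Since $\dim Y'<\dim Y$, the induction hypothesis completes the proof.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:normalizer}]
It suffices to show that, when $A$ is a $p$-group, a bounded power of $h$
centralizes $A$. The factorial of the bound then works for all Sylow subgroups
of a general $A$ at once.

By Proposition \ref{prop:abelian}, $A_1=A^{[e]}$ has a fixed point. Since $G$
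acts trivially on $H^*(X;\FF_p)$, Lemma \ref{lemma:components} applies with
$\lambda=1$. So a bounded power of $h$ preserves a component of $X^{A_1}$. The
weights of $A_1$ are constant along that component, and this power of $h$
permutes them. There are at most $n$ of them and they separate the elements of
$A_1$. Hence a bounded power of $h$ centralizes $A_1$.

By Proposition \ref{prop:rank}, $A/A_1$ has bounded order. So some bounded
power $h_1$ of $h$ acts trivially on both $A_1$ and $A/A_1$. Then
$a\mapsto[a,h_1]$ defines a homomorphism $A/A_1\to A_1$, and $h_1^e$
centralizes $A$.
\end{proof}

\section{Proof of Theorem \ref{thm:p}}\label{s:p}

\subsection{}
The theorem follows from the next proposition, whose proof is purely
topological.

\begin{prop}\label{prop:rank2}
Let $n\geq1$ and let $p>n+1$ be a prime. Let $E=(\ZZ/p)^2$ act on a closed
manifold $Y$ of dimension at most $2n$. If at least $n+1$ of the subgroups of
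order $p$ of $E$ act maximally, then $E$ acts maximally.
\end{prop}

Let $p>n+1$. We prove by induction on $|P|$ that every finite $p$-subgroup
$P\subset\Ham(X,\omega)$ acts maximally. If $P$ is cyclic, this is Theorem
\ref{thm:floer}. Otherwise $P$ has a normal subgroup $K$ with
$P/K\simeq(\ZZ/p)^2$. By induction, $K$ and the subgroups strictly between $K$
and $P$ act maximally on $X$. So all subgroups of order $p$ of $P/K$ act
maximally on $X^K$, and Proposition \ref{prop:rank2} gives
$$b_p(X^P)=b_p(X^K)=b_p(X).$$
In particular $P$ has a fixed point, so it embeds in $\U(n)$. The degrees of
the irreducible representations of $P$ are powers of $p$, and $p>n$. Hence $P$
is abelian and can be generated by $n$ elements.

Now let $p\leq n+1$. Take $X=\CC P^{p-1}\times(S^2)^{n+1-p}$ with a standard
product form. Let $P\subset\PU(p)\subset\Ham(X,\omega)$ be generated by the
cyclic permutation of the coordinates and by the diagonal matrices whose
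entries are $p^2$-th roots of unity. This is a nonabelian $p$-group. Its
diagonal subgroup fixes only the coordinate points of $\CC P^{p-1}$, and these
are permuted cyclically. So $X^P=\emptyset$. This proves Theorem \ref{thm:p},
assuming Proposition \ref{prop:rank2}.

\subsection{Reduction to a statement on complexes of modules}
From now on $p>n+1$, so $p$ is odd. Let $\KK=\FF_{p^2}$. Choose generators
$g_1,g_2$ of $E$ and put $x_i=g_i-1$, so that
$\KK E=\KK[x_1,x_2]/(x_1^p,x_2^p)$. Fix $a\in\KK\setminus\FF_p$, put
$t=x_1+ax_2$, and let
$$R=\KK[t]/(t^p)\subset\KK E.$$
This is a shifted cyclic subgroup in the sense of Carlson \cite{Ca}. For every
proper subgroup $Z\subset E$ the module $\KK[E/Z]$ is free over $R$. This is
clear if $Z=1$. If $|Z|=p$, it holds because $a\notin\FF_p$ forces the image of
$t$ to generate the augmentation ideal of $\KK[E/Z]$.

The algebra $\Ext_R^*(\KK,\KK)$ is the tensor product of an exterior algebra on
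a class $\theta$ of degree $1$ and a polynomial algebra on a class $u$ of
degree $2$. For a bounded complex $M$ of modules over an augmented algebra
$\Lambda$, write $\HH^*(\Lambda;M)=\Ext^*_\Lambda(\KK,M)$.

\begin{lemma}\label{lemma:algebra}
Let $M$ be a bounded complex of finite dimensional $\KK E$-modules whose
cohomology $V$ is a trivial $E$-module concentrated in degrees $0,\dots,2n$.
Suppose that for at least $n+1$ subgroups $Z\subset E$ of order $p$ the
spectral sequence $H^*(Z;V)\Rightarrow\HH^*(\KK Z;M)$ degenerates at the second
page.
\begin{enumerate}
\item If $V\neq0$, then $\HH^N(R;M)\neq0$ for arbitrarily large $N$.
\item Suppose that $V^0=V^{2n}=0$, and that the kernel and the image of
multiplication by $\theta$ on $\HH^*(R;M)$ agree in large degrees. Then
$\dim\HH^N(R;M)=\dim V$ for all large $N$.
\end{enumerate}
\end{lemma}

\begin{proof}[Proof of Proposition \ref{prop:rank2}]
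The subgroups that act maximally generate $E$. By (S1) we may assume that $Y$
is connected. Let $M=C^*(Y;\KK)$ be the cochain complex of an equivariant
triangulation. By (S2), $M$ satisfies the initial hypotheses of Lemma
\ref{lemma:algebra}.

The relative cochains $C^*(Y,Y^E;\KK)$ form a bounded complex of free, hence
injective, $R$-modules. So restriction gives an isomorphism
\begin{equation}\label{eq:localization}
\HH^*(R;M)\simeq\Ext^*_R(\KK,\KK)\otimes H^*(Y^E;\KK)
\qquad\text{in large degrees,}
\end{equation}
compatible with multiplication by $\theta$. Thus $\dim\HH^N(R;M)=b_p(Y^E)$ for
large $N$, and the kernel and image of $\theta$ agree in large degrees.

By part (1) of the lemma there is a fixed point $y$. Restriction to $y$ splits
off a summand $\KK$ of $M$ in degree $0$. If $H^{2n}(Y;\KK)\neq0$, then $Y$ is
orientable of dimension $2n$. The cochains of $Y$ relative to the complement of
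an invariant open disc around $y$ then give a morphism $\KK[-2n]\to M$ in the
derived category of $\KK E$. It is an isomorphism on $H^{2n}$, so truncation
provides a left inverse. In all cases,
$$M\simeq\KK\oplus M'\oplus H^{2n}(Y;\KK)[-2n]$$
in the derived category, where $M'$ has cohomology only in degrees
$1,\dots,2n-1$.

Being a direct summand of $M$, the complex $M'$ satisfies the hypotheses of
part (2). Adding the contributions of the three summands, we get
$\dim\HH^N(R;M)=b_p(Y)$ for large $N$. By \eqref{eq:localization},
$b_p(Y^E)=b_p(Y)$.
\end{proof}

The rest of this section proves Lemma \ref{lemma:algebra}. The idea is to
separate the polynomial part of the cohomology of $E$ from the nilpotent part
at the level of cochains. In general $p$-fold Massey products prevent this, but
they do not interfere below dimension $2p-2$. Hanke \cite{Ha} exploited a
similar phenomenon for large primes by means of tame homotopy theory. Our method
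is elementary and gives the exact range.

\subsection{Weights of cochains}
Let $\Lambda$ be a finite dimensional augmented $\KK$-algebra with nilpotent
augmentation ideal $\mm$. Let
$$\aA(\Lambda)=\bigoplus_{j\geq0}(\mm^{\otimes j})^*$$
be the differential graded algebra of normalized cochains, whose cohomology is
$\Ext_\Lambda^*(\KK,\KK)$. We say that a $j$-cochain has \emph{weight at most
$m$} if it vanishes on $\mm^{i_1}\otimes\dots\otimes\mm^{i_j}$ whenever
$i_1+\dots+i_j>m$. Bounds on weights add under products. They are preserved by
the differential $d$ and by restriction along homomorphisms of augmented
algebras.

We only use the algebras $\KK E$, $R$, and $\KK Z\simeq R$ with $|Z|=p$. These
are graded by the degree in their variables, so each $\aA(\Lambda)$ is a direct
sum of subcomplexes of pure weight. In particular, \emph{an exact cochain of
weight at most $m$ has a primitive of weight at most $m$}.

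The periodic resolution over $R$ shows that $\theta$ has weight $1$ and $u$ has
weight $p$. Likewise, $H^*(E;\KK)$ has exterior generators $\theta_1,\theta_2$
of weight $1$ and polynomial generators $u_1,u_2$ of weight $p$, pulled back
along the two projections $E\to\ZZ/p$. If $Z$ is generated by
$g_1^{c_1}g_2^{c_2}$, then $u_i$ restricts to $c_iu$ on $Z$.

For integers $r\geq0$ define
$$w(2r)=r(p+1),\qquad w(2r+1)=r(p+1)+2.$$
Since $p\geq3$, we have
\begin{equation}\label{eq:superadditive}
w(\ell)+w(\ell')\leq w(\ell+\ell').
\end{equation}
We will also use the identities
\begin{equation}\label{eq:gap}
rp-w(2r-1)=p-1-r=(r+1)p-1-w(2r),
\end{equation}
the first of them for $r\geq1$. The common value is at least $1$ if $r\leq n$,
and at least $2$ if $r\leq n-1$. This is where the hypothesis $p>n+1$ enters.

\subsection{A model with controlled weights}
Let $M$ and $V$ be as in Lemma \ref{lemma:algebra}, and write
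$\aA=\aA(\KK E)$. The groups $\HH^*(\KK E;M)$ are computed by $\aA\otimes M$
with the differential $d+d_M+\tau$, where $\tau\in\aA^1\otimes\End(M)$ encodes
the action of $\mm$. We use the usual sign conventions; signs will play no
role.

Choose a $\KK$-linear contraction of $M$ onto $V$, with inclusion $\iota$,
projection $\pi$ and homotopy $\eta$. The homological perturbation lemma
\cite{Cr} replaces $\aA\otimes M$ by the complex $\aA\otimes V$ with the
differential $d+D$, where
$$D=\sum_{\ell=0}^{2n}D_\ell,\qquad
D_\ell=\pm\pi\tau(\eta\tau)^\ell\iota\in\aA^{\ell+1}\otimes\End^{-\ell}(V),
\qquad dD+D^2=0.$$
Here $\End^{-\ell}(V)$ consists of the maps lowering degree by $\ell$. We have
$D_0=0$, since $E$ acts trivially on $V$. The equivalence between the two
complexes is $\aA$-linear. It respects the filtration by degree in $\aA$, which
defines the spectral sequence. Restricting $D$ to $R$ or to $\KK Z$ gives the
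corresponding model for that algebra.

If $\gamma\in\aA^\ell\otimes\End^{-\ell}(V)$ with $\ell\geq1$, conjugation by
$1+\gamma$ gives an isomorphic model, in which $D$ is replaced by
$$(1+\gamma)^{-1}\bigl(d\gamma+D(1+\gamma)\bigr).$$
We call this a \emph{change of gauge}. It leaves $D_i$ unchanged for $i<\ell$
and adds $d\gamma$ to $D_\ell$.

Call an element of $\aA\otimes\End^{-\ell}(V)$ \emph{light} if it has weight at
most $w(\ell)$. Call a sum of such elements, for various $\ell\geq0$, light if
each summand is. By \eqref{eq:superadditive}, the light elements form a
subalgebra stable under $d$. We use the same terminology over $R$ and $\KK Z$.

\begin{lemma}\label{lemma:light}
After changes of gauge, $D$ is light.
\end{lemma}

\begin{proof}
Suppose that $D_1,\dots,D_{\ell-1}$ are light, where $1\leq\ell\leq2n$. Then
$$dD_\ell=-\sum_{0<i<\ell}D_iD_{\ell-i}$$
is light and exact, so it has a light primitive. Hence $D_\ell$ is the sum of a
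light element and a cocycle.

Consider the monomial basis of $H^{\ell+1}(E;\KK)$. If $\ell=2r$, all monomials
have weight $rp+1\leq w(\ell)$, so a change of gauge makes $D_\ell$ light.
Suppose that $\ell=2r-1$, so that $r\leq n$. The monomials divisible by
$\theta_1\theta_2$ have weight $(r-1)p+2\leq w(\ell)$. So after a change of
gauge
$$D_\ell=L+\Phi,$$
where $L$ is light and $\Phi$ is a cocycle whose class is a matrix of
homogeneous polynomials of degree $r$ in $u_1,u_2$. It remains to prove that
this class is zero.

Restrict $D$ to one of the subgroups $Z$ for which the spectral sequence
degenerates. In any gauge over $\KK Z$, the first nonzero component $D_i$ is a
cocycle. Its class is the differential $d_{i+1}$ of the spectral sequence on
$H^0(Z;V)=V$, so $D_i$ is exact. If $i<\ell$ and $D_i$ is light, we can
therefore remove it by a change of gauge with $\gamma$ light. Such a change
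adds only light terms to the components of index at most $\ell$, since products
of $\gamma$ and $\Phi$ have index greater than $\ell$.

Doing this for $i=1,\dots,\ell-1$, we find a light element $L'$ such that
$L'+\Phi|_Z$ is exact. Now $L'$ is a cocycle of degree $2r$ and of weight at
most $w(2r-1)<rp$, by \eqref{eq:gap}. The group $H^{2r}(Z;\KK)$ is spanned by
$u^r$, which has weight $rp$. So $L'$ is exact, and hence so is $\Phi|_Z$.

Thus each entry of the class of $\Phi$ is a binary form of degree $r\leq n$
vanishing at $n+1$ distinct points of the projective line. So $\Phi$ is exact,
and a change of gauge over $\KK E$ removes it.
\end{proof}

\subsection{Completion of the proof}
We can now prove Lemma \ref{lemma:algebra}. Choose $D$ light and restrict it to
$R$. Put $H=\Ext_R^*(\KK,\KK)$ and choose a weight preserving contraction of
$\aA(R)$ onto $H$. A second application of the perturbation lemma gives a
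differential $\partial$ on $H\otimes V$ whose cohomology is $\HH^*(R;M)$.
Transporting multiplication by the weight one cocycle $\theta$ through this
equivalence gives a chain map $\Theta$ of degree $1$ on $H\otimes V$.

Let $\partial_\ell$ and $\Theta_\ell$ be the components that lower the degree
in $V$ by $\ell$. They raise the degree in $H$ by $\ell+1$. The map
$\partial_\ell$ is a sum of compositions of weight preserving maps and of
operators $D_i$ whose indices add up to $\ell$. The same is true of
$\Theta_\ell$, with one extra factor $\theta$. By \eqref{eq:superadditive},
\begin{equation}\label{eq:bounds}
\begin{aligned}
&\partial_\ell\text{ raises the weight by at most }w(\ell),\\
&\Theta_\ell\text{ raises the weight by at most }w(\ell)+1.
\end{aligned}
\end{equation}
Moreover $\partial_0=0$, and $\Theta_0$ is multiplication by $\theta$ on $H$.

Write $H\otimes V=P\oplus Q$, where $P=\KK[u]\otimes V$ and
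$Q=\theta\,\KK[u]\otimes V$. Consider a map that raises the degree in $H$ by
$\ell+1$.
\begin{itemize}
\item If it has a nonzero component $P\to P$ or $Q\to Q$, then $\ell=2r-1$ for
some $r$, and that component raises the weight by exactly $rp$.
\item If it has a nonzero component $Q\to P$, then $\ell=2r$ for some $r$, and
that component raises the weight by exactly $(r+1)p-1$.
\end{itemize}
Since $\ell\leq2n$, we have $r\leq n$ in both cases. By \eqref{eq:gap} and
\eqref{eq:bounds}, $\partial$ has no such components. In other words
$$\partial P\subseteq Q,\qquad\partial Q=0.$$

For $N>2n$, both $P^N$ and $Q^{N+1}$ are identified with the sum of the spaces
$V^q$ with $q\equiv N\pmod 2$. Under this identification,
$\partial\colon P^N\to Q^{N+1}$ becomes an endomorphism $B_N$ that strictly
lowers $q$. For large $N$,
\begin{equation}\label{eq:kercoker}
\HH^N(R;M)=\Ker B_N\oplus\Coker B_{N-1}.
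\end{equation}
A nilpotent endomorphism of a nonzero space has a nonzero kernel. This proves
part (1).

Assume now the hypotheses of part (2). Then only $\ell\leq2n-2$ can occur, so
$r\leq n-1$ in both cases above. By \eqref{eq:gap} and \eqref{eq:bounds}, the
image of $\Theta$ also lies in $Q$. The map $\Theta\colon P^N\to Q^{N+1}$
becomes an endomorphism $T_N$ which is the identity plus terms that lower $q$.
So $T_N$ is invertible and $T_N^{-1}B_N$ is nilpotent.

Suppose that $B_N\neq0$ for some large $N$. Then there is a nonzero $v\in P^N$
lying in both the kernel and the image of $T_N^{-1}B_N$. Thus $v$ is a cocycle
and $\Theta v$ is a coboundary. By hypothesis, the class of $v$ is a multiple
of $\theta$, so $v=\Theta z+\partial z'$ for some $z$ and $z'$. The right hand
side lies in $Q$, which is a contradiction. Hence $B_N=0$ for all large $N$,
and \eqref{eq:kercoker} gives $\dim\HH^N(R;M)=\dim V$. \qed

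\section{Proof of Corollaries \ref{cor:linear} and \ref{cor:symp}}\label{s:cor}

Let $\Gamma\subset\Ham(X,\omega)$ be locally finite. For each finite subgroup
$G\subseteq\Gamma$, the set of points whose $G$-orbit has at most $C(n)$
elements is closed, and it is nonempty by Theorem \ref{thm:main}. These sets
have the finite intersection property, so they have a common point $x$. Then
$[\Gamma:\Gamma_x]\leq C(n)$. The group $\Gamma_x$ acts faithfully on $T_xX$,
since its elements have finite order. The induced representation of $\Gamma$ is
faithful and has real dimension at most $2nC(n)$. Finally, Theorem
\ref{thm:main} shows that a nonabelian finite simple subgroup of
$\Ham(X,\omega)$ has order at most $C(n)$. This proves Corollary
\ref{cor:linear}.

Now let $G\subset\Symp_0(X,\omega)$ be finite and put
$G_1=G\cap\Ham(X,\omega)$. The flux homomorphism \cite[\S10.2]{MS} shows that
$G_1$ contains $[G,G]$. By Theorem \ref{thm:main}, $A=G_1^{[C(n)!]}$ is
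abelian. It is normal in $G$, and $k=|G_1/A|$ is bounded by Proposition
\ref{prop:rank}.

Let $G_2\supseteq A$ consist of the elements of $G$ that act trivially on both
$A$ and $G_1/A$. It has bounded index by Propositions \ref{prop:normalizer} and
\ref{prop:rank}. Commutators in $G_2/A$ are central and have order dividing
$k$, so the $k$-th powers in $G_2/A$ are central. Put $G_3=G_2^{[k]}A$. Then
$G_3/A$ is abelian and $A$ is central in $G_3$. So $G_3$ is nilpotent of class
at most $2$, and it has bounded index by Proposition \ref{prop:rank}. This
proves Corollary \ref{cor:symp}.

\appendix

\section{Avoiding the classification of finite simple groups}

We prove Theorem \ref{thm:MT} by adapting the counting argument in Jordan's
original proof of his theorem (see \cite{Breu}). We also use a theorem of
Shunkov \cite{Shu} which predates the classification: \emph{a locally finite
group whose abelian subgroups have finite rank has a locally soluble normal
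subgroup of finite index}. The constant obtained in this way is not effective.

Fix $J$ and $r$, and let $\gG$ be the class of groups satisfying the hypothesis
of Theorem \ref{thm:MT}. In this appendix, bounds may depend on $J$ and $r$.
The class $\gG$ is closed under sections. Indeed, a minimal subgroup mapping
onto a given soluble section is soluble, because the kernel lies in its
Frattini subgroup. Every $G\in\gG$ has the following properties.
\begin{enumerate}
\item[(a)] The order of $G$ is bounded in terms of its exponent.
\item[(b)] For every abelian subgroup $A$, the order of $N_G(A)/C_G(A)$ is
bounded.
\item[(c)] If $|L/Z(L)|\leq m$ for every subnormal quasisimple subgroup $L$ of
$G$, then $G$ has an abelian subgroup of index bounded in terms of $m$.
\end{enumerate}
For (a), consider the Sylow subgroups. For (b), let $h$ normalize $A$. The
soluble group $\la A,h\ra$ has a normal abelian subgroup $B$ of index dividing
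$J!$. So $h^{J!}$ acts trivially on $A\cap B$ and on $A/(A\cap B)$, and its
$J!$-th power centralizes $A$. Now apply (a).

For (c), recall that every nonabelian simple group has a nonabelian soluble
subgroup, for instance a minimal nonabelian one. So there are at most
$\log_2J$ subgroups $L$. By Schur's theorem their product $L(G)$ has order
bounded in terms of $m$. Let $F$ be the Fitting subgroup. Using (a) and (b),
the argument of \S\ref{ss:main} gives a characteristic abelian subgroup
$B\subseteq F$ of bounded index, such that a bounded power of any $h\in G$ acts
on $F$ as an element of $B$ does. A further power, bounded in terms of $m$,
also centralizes $L(G)$. Since $F$ centralizes $L(G)$ and
$C_G(F\,L(G))\subseteq F$, the exponent of $G/B$ is bounded in terms of $m$.
Apply (a) again.

\begin{lemma}\label{lemma:counting}
For each $k\geq1$, there are only finitely many nonabelian simple groups
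$G\in\gG$ such that $U(x)=C_G(x)^{[k]}$ is abelian for all $x\neq1$.
\end{lemma}

\begin{proof}
In this proof bounds may also depend on $k$. Call an abelian subgroup $T$ a
\emph{torus} if $T^{[k^4]}\neq1$ and $U(z)^{[k]}\subseteq T$ for all
$z\in T\setminus\{1\}$. If two tori $T,T'$ share an element $z\neq1$, then
$T^{[k]}\subseteq U(z)$, and so $T^{[k^2]}\subseteq T'$. Applying this twice
shows that having nontrivial intersection is an equivalence relation on tori.

To each equivalence class attach the subgroup $B$ generated by the groups
$T^{[k^2]}$ with $T$ in the class, and call it the \emph{core} of the class. It
is nontrivial and lies in every torus of the class. Hence distinct cores
intersect trivially.

If $1\neq z\in B$, the $k^4$-th power of any element of $C_G(z)$ lies in $B$.
By (a) and (b), $[N_G(B):B]$ is at most some bounded number $b$. The nontrivial
elements of the conjugates of $B$ therefore make up at least a fraction
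$1/(2b)$ of $G$. So there are $s\leq2b$ conjugacy classes of cores. Let
$N_1,\dots,N_s$ be the normalizers of representatives. Since $G$ is simple,
$|N_i|<|G|$.

By (a) there is a bounded $m$ such that no group in $\gG$ of order greater than
$m$ has exponent dividing $k^6\,b!$. Let $x\neq1$ satisfy $|C_G(x)|>m$. Put
$A=U(x)$, so that $A^{[k^5]}\neq1$. Choose $1\neq y\in A^{[k^2]}$ and let
$T=U(y)$. Then $A^{[k]}\subseteq T$ and $y\in T^{[k]}$. For $1\neq z\in T$ we
get $y\in U(z)$, so $U(z)\subseteq C_G(y)$ and $U(z)^{[k]}\subseteq T$. Thus
$T$ is a torus.

The core $B(x)$ of the class of $T$ contains the nontrivial group
$C_G(x)^{[k^4]}$, and this property characterizes it. In particular
$C_G(x)\subseteq N_G(B(x))$. Conversely, let $B$ be a core and $N=N_G(B)$, and
let $1\neq x\in N$ satisfy $|C_N(x)|>m$. Some $c\in C_N(x)$ has
$c^{k^4b!}\neq1$. This element lies in both $B$ and $B(x)$, so $B=B(x)$.

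Consequently, the nontrivial conjugacy classes of $G$ with centralizer of order
greater than $m$ correspond bijectively to the classes of the same kind in
$N_1,\dots,N_s$, and the centralizers agree. In any finite group, the
reciprocals of the orders of the centralizers, summed over the conjugacy
classes, add up to $1$. Comparing these identities for $G$ and for the $N_i$
gives
\begin{equation}\label{eq:class}
\sum_{i=1}^s\frac1{|N_i|}-\frac1{|G|}\in\frac1{m!}\,\ZZ.
\end{equation}

Suppose that $|G|\to\infty$ along a sequence of such groups. We may assume that
$s$ is constant, and that each $|N_i|$ is constant or tends to infinity. By
\eqref{eq:class}, the sum of the terms $1/|N_i|$ that tend to zero is
eventually equal to $1/|G|$. But this sum is either empty or greater than
$1/|G|$, which is a contradiction.
\end{proof}

By (c), to prove Theorem \ref{thm:MT} it suffices to show that $\gG$ contains
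only finitely many nonabelian simple groups. Suppose otherwise. Apply (c) to
centralizers and use Lemma \ref{lemma:counting}. This shows that, for every
$m$, all but finitely many nonabelian simple groups $S\in\gG$ have a proper
quasisimple subgroup $L$ with $|L/Z(L)|>m$. Send $S$ to such a quotient
$L/Z(L)$ of the largest order. This map is defined for all but finitely many
$S$, it decreases the order, and it has finite fibers. By K\"onig's lemma there
is an infinite sequence $S_1,S_2,\dots$ in $\gG$ with $S_i\simeq L_i/Z(L_i)$
for some quasisimple $L_i\subsetneq S_{i+1}$.

Let $\widehat S_i$ be the universal central extension of $S_i$. The map
$\widehat S_i\to L_i\subset S_{i+1}$ lifts to a homomorphism
$\widehat S_i\to\widehat S_{i+1}$ with central kernel. The direct limit
$\Gamma$ is locally finite, and the image of $\widehat S_i$ in $\Gamma$ is a
perfect central extension of $S_i$.

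A Sylow $p$-subgroup $P$ of $S_i$ has a presentation with boundedly many
generators and relations. So $H_2(P;\ZZ)$ has bounded rank, and hence so does
the $p$-part of the Schur multiplier of $S_i$. It follows that the abelian
sections of the groups $\widehat S_i$ have bounded rank, and so do the abelian
subgroups of $\Gamma$. By Shunkov's theorem, $\Gamma$ has a locally soluble
normal subgroup of finite index. This index bounds the order of every $S_i$,
which is a contradiction. \qed

\end{document}
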